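\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Critical exponents of spin chains]{Critical Exponents and a
Thouless-Like Effect in Translation Invariant Spin Chains with Continuous
Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Long range $O(N)$ chain, lower critical dimension, critical
exponents, Thouless' effect, essential singularity}

\begin{document}

\begin{abstract}
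We study the classical $N$-vector ferromagnet on $\mathbb Z$, $N\ge2$, with
the translation invariant interaction $l(r)r^{-2}$, where $l$ grows slowly.
For $l(r)=r^\ep$ we prove the critical exponents predicted by Kosterlitz in
1976, to leading order in $\ep$: the magnetization exponent is $1/2+o(1)$,
and the correlation length exponent is $(1+o(1))/\ep$. For a class of
interactions with $l(r)\sim{\rm const.}(\log r)^\lambda$, $\lambda>1$, we
prove that the critical behaviour found by Bleher and Major in Dyson's
hierarchical model occurs in the actual chain. The magnetization is of order
$(\beta-\beta_c)^{1/2}$, the logarithm of the correlation length is of order
$(\beta_c-\beta)^{-1/(\lambda-1)}$, and at $\beta_c$ the normalized mean spin
becomes uniformly distributed on the unit sphere, with non-Gaussian radial
fluctuations. For $N\le4$, hence for the XY and Heisenberg chains, the
susceptibility is finite at all $\beta<\beta_c$ and diverges according to the
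same laws as the correlation length.
\end{abstract}

\maketitle

\noindent{\bf Contents}

\medskip\noindent
\begin{tabular}{rl}
1.& Introduction. Statement of the Main Results.\\
2.& Reformulation in Terms of Random Fields. Plan of the Proof.\\
3.& Statement of the Auxiliary Theorems.\\
4.& Basic Estimates in a Box.\\
5.& Estimates on the Influence of the Boundary. The proof of Theorem 3.1.\\
6.& Estimates for Invariant Observables. The proof of Theorem 3.2.\\
7.& The Recursion and Its Derivative. The proof of Theorems 3.3 and 3.4.\\
8.& The Critical Region. The proof of Theorems 1.1 and 1.2.\\
  & References
\end{tabular}

\section{Introduction. Statement of the Main Results.}

Our model consists of spins $\sigma_x$ on the unit sphere of $\mathbb R^N$,
$N\ge2$, with the uniform free measure. On a ring of even length $L$ its
Hamiltonian is
\[
\mathcal H_L(\sigma)=-\sum_{\{x,y\}}\sum_{k\in\mathbb Z}J(|x-y+kL|)\,
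\sigma_x\cdot\sigma_y,\qquad J(r)=\frac{l(r)}{r^2}.
\]
For each inverse temperature $\beta$ we fix an arbitrary limit point of the
Gibbs measures as $L\to\infty$. Its correlation function, spontaneous
magnetization and susceptibility are
\[
S_\beta(r)=\E\,\sigma_0\cdot\sigma_r,\qquad
M(\beta)=\lim_{r\to\infty}S_\beta(r)^{1/2},\qquad
\chi(\beta)=\sum_{r\in\mathbb Z}S_\beta(r).
\]

The choice $l\equiv1$ puts the chain at its lower critical dimension. Simon
\cite{Si} proved that the symmetry is then never broken. For the interactions
considered below there is long range order at low temperatures precisely when
\begin{equation}\label{G}
G(r)=\frac{N-1}{\pi^2}\int_r^\infty\frac{ds}{s\,l(s)}
\end{equation}
is finite, see \cite{FILS} and \cite{BPK}. We want to know how this order
disappears when the temperature is raised.

For $l(r)=r^\ep$ an answer was proposed by Kosterlitz \cite{Ko} and by
Br\'ezin, Zinn-Justin and Le Guillou \cite{BZL}, see also \cite{HZ}. Their
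formal renormalization group calculation is the long range version of the
$2+\ep$ expansion of the nonlinear sigma model. It gives a correlation length
exponent $\nu\sim1/\ep$, a susceptibility exponent $\gamma\sim1/\ep$, and a
magnetization exponent tending to $1/2$.

Rigorous information about these temperature singularities has come from
hierarchical models. Dyson \cite{Dy} conjectured that a hierarchical
Heisenberg chain never has the jump of the magnetization which Thouless
\cite{Th} predicted for the inverse square Ising chain. Bleher and Major
\cite{BM} confirmed this for a class of slowly growing $l$ and nearly Gaussian
free measures. They obtained the exponent $1/2$ and a super-polynomial
divergence of the correlation length. They also discovered that at the
critical point the normalized mean spin concentrates on a sphere, which they
called a Thouless-like effect. A hierarchical sigma model was analysed earlier
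by Gaw\c edzki and Kupiainen \cite{GK}. These works iterate a finite
dimensional integral equation, and no such equation exists for a translation
invariant chain. For translation invariant long range $O(N)$ models, Slade
\cite{Sl} computed non-classical exponents near the {\it upper} critical
dimension. To our knowledge the temperature exponents near the lower critical
dimension have not been established before.

We work under the following assumptions.

\medskip\noindent{\bf Condition 1.} $J(r)=\int_0^\infty e^{-ur}\,\Pi(du)$ for
real $r\ge1$, with a positive measure $\Pi$.

\medskip\noindent{\bf Condition 2.} $l(1)=1$, and
$1\le l(s)/l(r)\le(s/r)^\ep$ for $s\ge r\ge1$.

\medskip\noindent{\bf Condition 3.} $G(1)<\infty$.

\medskip
They hold for $J(r)=r^{-2+\ep}$. They also hold, with $\ep=a\lambda$, for
\[
J(r)={\rm const.}\int_0^\infty e^{-ur}u\,\bigl(1+a\log_+(1/u)\bigr)^\lambda du
\sim{\rm const.}\,\frac{(\log r)^\lambda}{r^2},\qquad a>0,\ \lambda>1,
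\]
which corresponds to the example $l_n=(1+an)^\lambda$ of \cite{BM}.

Correlations in a long range ferromagnet do not decay exponentially. We
therefore define the correlation length for $\beta<\beta_c$ as the distance at
which they depart from the critical ones:
\[
\xi(\beta)=\min\{r\colon S_\beta(r)\le\tfrac12S_{\beta_c}(r)\}.
\]
For every $N\ge2$ there are numbers $\ep_0>0$ and $c>0$ for which the
following two theorems hold.

\begin{theorem}[Kosterlitz's exponents]\label{T1}
Let $J(r)=r^{-2+\ep}$, $0<\ep<\ep_0$. There is a number
$\beta_c=\frac{N-1}{\pi^2\ep}(1+O(\ep^c))$ such that $M(\beta)>0$ for
$\beta>\beta_c$, $M(\beta_c)=0$, and for all sufficiently small $t>0$
\begin{align}
t^{1/2+\ep^c}&\le M(\beta_c+t)\le t^{1/2-\ep^c},\label{1M}\\
t^{-(1-\ep^c)/\ep}&\le\xi(\beta_c-t)\le t^{-(1+\ep^c)/\ep}.\label{1xi}
\end{align}
If $N\le4$, then $\chi(\beta)<\infty$ for all $\beta<\beta_c$, and
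\eqref{1xi} also holds with $\chi$ in place of $\xi$.
\end{theorem}

\begin{theorem}[The marginal chain]\label{T2}
Assume Conditions 1 and 2 with $\ep<\ep_0$, and let
$l(r)\sim{\rm const.}(\log r)^\lambda$, $\lambda>1$. Put
$\bar\sigma_r=r^{-1}(\sigma_1+\dots+\sigma_r)$. There is a number $\beta_c$
with the following properties.
\begin{enumerate}
\item $M(\beta)>0$ for $\beta>\beta_c$, $M(\beta_c)=0$, and as $t\downarrow0$
\[
M(\beta_c+t)\asymp t^{1/2},\qquad \log\xi(\beta_c-t)\asymp t^{-1/(\lambda-1)}.
\]
If $N\le4$, then $\chi(\beta)<\infty$ for all $\beta<\beta_c$, and
$\log\chi(\beta_c-t)\asymp t^{-1/(\lambda-1)}$.
\item For $\beta\ge\beta_c$ we have $S_\beta(r)-M^2(\beta)\sim G(r)/\beta$ as
$r\to\infty$.
\item For $\beta\ge\beta_c$, in particular at the critical point, the law of
$\bar\sigma_r/(\E|\bar\sigma_r|^2)^{1/2}$ tends to the uniform distribution on
the unit sphere.
\item For $\beta\ge\beta_c$ the variable
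$\beta\,l(r)\bigl(|\bar\sigma_r|^2-\E|\bar\sigma_r|^2\bigr)$ tends in law to
\[
-\sum_h\bigl(|X(h)|^2-\E|X(h)|^2\bigr).
\]
Here $h$ runs over the $L^2$-normalized Haar functions of mean zero on $[0,1]$,
and $X$ is the centered Gaussian field with $N-1$ independent components of
variance $(2\pi^2)^{-1}\int|\hat h(p)|^2|p|^{-1}dp$.
\end{enumerate}
\end{theorem}

Let us indicate the limits of these results. As in \cite{BM}, the slow growth
of $l$ serves as a small parameter. Theorem \ref{T1} confines the exponents to
short intervals, but it does not assert that they exist as limits for a fixed
$\ep$. For $N\ge5$ we follow the model with $\beta<\beta_c$ only until the
correlations have dropped far below the critical ones. We do not prove that
$M=0$ or $\chi<\infty$ there, because our last step uses a correlation
inequality for $N\le4$.

Several familiar devices enter the proof. These are Gaussian domination
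\cite{FILS}, finite range decompositions \cite{BGM}, conditioning on auxiliary
Gaussian fields (see \cite{BBD}), local Ward identities \cite{DLP,AS}, a
diamagnetic inequality \cite{BFS}, Nummelin's splitting \cite{Nu}, van den
Berg's disagreement argument \cite{vdB}, and the weighted norms of Harris'
theorem (see \cite{HM}). The new point is the way in which they control the
temperature derivative on all scales, without any description of the
configurations for which the spin wave approximation fails.

Section 2 introduces the random fields, and Section 3 states four auxiliary
theorems. They are proved in Sections 4--7. The main results are derived from
them in Section 8.

\section{Reformulation in Terms of Random Fields. Plan of the Proof.}

Until Section 8 we work on a ring, whose configurations are regarded as
periodic functions on $\mathbb Z$. Put $\phi=\sqrt\beta\,\sigma$ and
$\phi(b)=\la b,\phi\ra$. Let $\bar\phi_B$ be the mean of $\phi$ over $B$.
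Kernels act by convolution. Let $\LL$ be the operator with symbol
$\LL(p)=2\sum_{r\ge1}J(r)(1-\cos pr)$. By Condition 2,
\begin{equation}\label{sym}
\LL(p)=\pi|p|\,l(1/|p|)\,(1+O(\ep+|p|)),\qquad |p|\le1,
\end{equation}
and the last factor tends to $1$ as $p\to0$ if $l$ is slowly varying.
Condition 1 makes the model reflection positive, both through sites and
through bonds. Hence Gaussian domination holds \cite{FILS}:
\begin{equation}\label{GD}
\E\exp\la b,\phi\ra\le\exp\tfrac12\la b,\LL^{-1}b\ra
\end{equation}
for every $\mathbb R^N$-valued $b$ with sum zero.

\medskip\noindent{\bf Constants and units.} We take a large even integer $R$,
the smallest multiple $A$ of $8$ above $(\log R)^2$, and
$\delta=\exp(-A^{3/4})$. Next we take a small $\tau$, then a large $K_*$, and
finally a small $\ep_0$. We always assume $\ep\le1/10$ and $R^{10\ep}\le2$.
The constants $C,c$ depend only on $N$, and $C_R$ may also depend on $R$. A
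quantity is {\it negligible} if it is bounded by a function of $R$ which
decreases faster than every power, uniformly in all other parameters, once
$\tau$ and $K_*$ are suitably chosen. Thus $\delta$ and $e^{-cA}\delta^{-C}$
are negligible, while $A^C=R^{o(1)}$.

Put $\ell_j=R^j$ and $l_j=l(\ell_j)$. In the {\it units of level $j$} we
measure lengths in $\ell_j$, spins in $l_j^{-1/2}$, external fields in
$l_j^{1/2}/\ell_j$ and kernels in $l_j/\ell_j^2$, and we write
$\int=\ell_j^{-1}\sum$. The Gibbs weight keeps its form in these units, and
$J(r)r^2$ lies between $1$ and $r^\ep$. Derivatives mean difference quotients,
and Sobolev norms are defined by the lattice Fourier transform.

Fix an even function $0\le\theta\le1$, equal to $1$ on $[-\frac12,\frac12]$
and to $0$ outside $(-1,1)$, with $|\theta^{(n)}|\le C^{n+1}n!^{5/4}$. Put
$\theta_a(x)=\theta(x/a)$.

\begin{lemma}\label{Lk}
There are even kernels $k_j$, $j\ge0$, with $0\le k_j\le J$ off the origin
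and $k_j(x)=J(|x|)$ for $|x|\ge\ell_j$, such that in the units of level $j$
\[
\hat k_j(p)\asymp1/\Omega(p),\qquad\Omega(p)=\exp(c_0|p|^{1/2}).
\]
\end{lemma}

\begin{proof}
For $j=0$ take $k_0(0)$ to be a large constant. Let $j\ge1$. By Condition 1,
$J$ is analytic and $|J(z)|\le J({\rm Re}\,z)$. So the Fourier transform of
$(1-\theta)J$ on the real line is $O(\exp(-c|p|^{4/5}))$. Let $\psi\ge0$ be
the product of $\theta_{1/2}*\theta_{1/2}$ and the symmetric stable density of
index $1/2$. Then $\hat\psi\asymp\exp(-|p|^{1/2})$, since $|p|^{1/2}$ is
subadditive. Put $k_j(x)=(1-\theta)J+C_1C_2\psi(C_2x)$. If $C_1$ is large, the
second term dominates the Fourier transform for every $C_2\ge2$. If $C_2$ is
then large, $k_j\le J$. Poisson summation transfers the estimate to the
lattice.
\end{proof}

Write $\kappa_j=\hat k_j(0)$ and $\Delta_j=k_j-k_{j+1}$. The kernel $\Delta_j$
has range less than $\ell_{j+1}$, and $\hat\Delta_j\asymp\hat k_j$. Let $Z_j$
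be Gaussian fields with $N$ independent components of covariance $\Delta_j$,
independent of each other and of $\phi$. Define
\begin{equation}\label{eta}
\eta_j=k_j\phi+\sum_{i\ge j}Z_i .
\end{equation}
By Bayes' formula, given all $\eta_i$, $i\ge j$, the spins have the weight
\begin{equation}\label{Phi}
e^\Phi,\qquad\Phi=\tfrac12\la\phi,(J-k_j)\phi\ra+\la\eta_j,\phi\ra .
\end{equation}
This is a ferromagnet of range less than $\ell_j$ in an external field.

We use the norms $\|v\|_{(s)}^2=\int|\hat v|^2\Omega^s\,dp$, $s=\frac12,1$.
The Cameron--Martin norm of $Z_j$ is equivalent to $\|\cdot\|_{(1)}$. Since
$\Omega$ is submultiplicative,
$\|\theta_{10A}e^{iqx}\|_{(1)}\le A^C\Omega(q)^{1/2}$. Fourier inversion
therefore gives, for $\Lambda\ge R$,
\begin{equation}\label{zoom}
\|\theta_{10A}\,v(\cdot/\Lambda)\|_{(1)}
+\Lambda\,\|\theta_{10A}\,(v(\cdot/\Lambda)-v(0))\|_{(1)}\le A^C\|v\|_{(1/2)} .
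\end{equation}

\medskip\noindent{\bf Boxes and rare events.} A {\it block} of level $j$ is an
interval of $\ell_j$ sites. A {\it box} $W$ of level $j$ consists of $2A$
consecutive blocks. We use only levels with $100A\ell_j\le L$. When discussing
a box we use the units of its level, write it as $[-A,A)$, call $[0,1)$ its
central block, and often omit the index $j$.

The {\it data} $\omega$ of $W$ are the field $\eta_j$ on $W$ and the spins in
the two end blocks. Its {\it inner variables} are the spins in $W$ and the
fields $\eta_i$, $i<j$, on $[-4,4]$. Condition on $\omega$, on the fields of
all levels $i\ge j$, and on all spins and fields outside $W$. By the finite
ranges of $J-k_j$ and $\Delta_i$, the law $\PP_\omega$ of the inner variables
depends only on $\omega$, and it is the same for all rings. Replacing one
factor at a time we get
\begin{equation}\label{CI}
\E\prod_{W\in\cS}F_W=\E\prod_{W\in\cS}\E_{\omega_W}F_W
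\end{equation}
for disjoint boxes of arbitrary levels and functions $F_W\ge0$ of their data
and inner variables.

Events $\mathcal B_W$ attached to boxes are called {\it $\vartheta$-rare} if
$\PP(\bigcap_{W\in\cS}\mathcal B_W)\le\vartheta^{|\cS|}$ on all rings, for all
families $\cS$ of disjoint boxes of the levels under consideration. The levels
may differ within a family. We use two rules.
\begin{itemize}
\item A union of $q$ kinds of $\vartheta$-rare events is
$q\vartheta^{1/q}$-rare.
\item If $\mathcal B_W$ is $\vartheta$-rare and is determined by the data and
inner variables of $W$, then $\{\PP_\omega(\mathcal B_W)\ge\delta\}$ is
$\vartheta/\delta$-rare, by \eqref{CI}.
\end{itemize}

\medskip\noindent{\bf Plan of the proof.} As long as the mean spin of a block
has a large length $\sqrt{K_j}$ in its own units, this length is almost
deterministic, and the transverse fluctuations are almost Gaussian. We prove
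this by induction, together with the fact that the chain \eqref{Phi} splits
into independent pieces at most places. It follows that the mean square block
spin $p_n$ decreases at each level by an amount which hardly depends on $\beta$.

To find critical exponents we must differentiate this recursion in $\beta$. We
regard the fields near a given point, from coarse levels to fine ones, as a
Markov chain. On rotation invariant functions modulo constants this chain has
only one slowly decaying direction. So all invariant perturbations on small
scales have proportional effects on large scales. We may therefore replace a
change of $\beta$ by a change of the interaction on the last $O(\log K_n)$
levels and above, whose effect we can compute.

\section{Statement of the Auxiliary Theorems.}

We shall construct numbers $\rho_0=\sqrt\beta,\rho_1,\dots$ which do not
depend on $L$. Put
\[
K_j=l_j\rho_j^2,\qquad d_B=l_j^{1/2}\,(|\bar\phi_B|-\rho_j)
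\quad\text{for a block $B$ of level $j$}.
\]

\noindent{\bf Definition of the stiff region.} {\it The pair $(n,\beta)$ is
stiff if $K_j\ge K_*$ for all $j\le n$.}

\begin{theorem}\label{A1}
If $(n-1,\beta)$ is stiff, then $\rho_n$ can be chosen so that
$|\rho_n-\rho_{n-1}|\le l_n^{-1/2}$ and
\begin{equation}\label{rad}
\E\exp\Bigl(\tau^{-1}\sum_{B\in\cS}|d_B|\Bigr)\le3^{|\cS|}
\end{equation}
for all families $\cS$ of disjoint blocks of levels at most $n$.
\end{theorem}

In particular, $\sqrt{K_n}$ decreases by at most $1$ in each step.

An {\it observable of level $i$} is an $O(N)$-invariant function $Y$ of the
spins and of $\eta_i$ in a box of level $i$. We write
$\|Y\|=\|Y-\E Y\|_{L^{400}}$, and $Y(z)$ for the translate of $Y$ centered at
$z$.

\begin{theorem}\label{A2}
There are an observable $o$ of level $0$ and $\sigma$-algebras $\mathcal F_j$
with the following properties. The fields of levels at least $j$, and all
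spins and fields outside $[-5A\ell_j,5A\ell_j]$, are
$\mathcal F_j$-measurable. Let $Y$ be an observable of level $i$ centered at
$0$, and put $[Y]_j=\E(Y|\mathcal F_j)-\E Y$. If $i\le n\le j$ and $(j,\beta)$
is stiff, then
\begin{align}
\|[Y]_j\|_{L^2}&\le C_RR^{-0.9(j-i)}\|Y\|,\label{c1}\\
\|[Y-\alpha o]_j\|_{L^2}&\le C_RR^{-1.3(n-i)-0.9(j-n)}\|Y\|,\label{c2}
\end{align}
with a number $\alpha=\alpha(Y,n)$.
\end{theorem}

Let $w_n$ be the probability kernel proportional to $\theta(x/\ell_n)$. Put
\[
p_n=\E|\phi(w_n)|^2,\qquad
G_n=\frac{N-1}{2\pi}\int_{-\pi}^{\pi}\frac{\hat w_n(p)^2}{\LL(p)}\,dp,\qquad
\varsigma_n=\frac1{K_n}+\frac{\ell_n}L .
\]
Then $p_0=\beta$. By \eqref{sym}, $G_n-G_{n+1}\asymp1/l_n$, with constants
depending on $R$.

\begin{theorem}\label{A3}
If $(n,\beta)$ is stiff and $L\ge\ell_{n+5}$, then
\[
|(p_n-p_{n+1})-(G_n-G_{n+1})|\le C_R\,\varsigma_n^c/l_n .
\]
\end{theorem}

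\begin{theorem}\label{A4}
If $(n+4,\beta)$ is stiff and $L=\ell_{n+5}$, then $dp_n/d\beta>0$, and
\[
\Bigl|\log\frac{dp_n}{d\beta}\Bigr|\le C_R+C_R\sum_{j<n}K_j^{-1-c}.
\]
\end{theorem}

\section{Basic Estimates in a Box.}

For a box $W$ of level $j$ with central block $B$ put
\[
\Gamma_W=\|\theta_{10A}(\phi-\bar\phi_B)\|^2_{H^{-1/4}}
+\|\theta_{10A}(\eta_j-Z_j-\kappa\bar\phi_B)\|_{(1)}^2
+\|\theta_{10A}Z_j\|_{(1/2)}^2 .
\]
The next estimate holds at all temperatures, and it allows nested boxes.

\begin{lemma}\label{LG}
If the central blocks of the boxes of any one level in $\cS$ are disjoint,
then $\E\exp\bigl(A^{-C}\sum_{W\in\cS}\Gamma_W\bigr)\le e^{|\cS|}$.
\end{lemma}

\begin{proof}
Let $q$ be a quadratic form with $0\le q(\phi)\le\frac14\la\phi,\LL\phi\ra$.
Write $e^q$ as a Gaussian mixture of exponentials. By \eqref{GD}, $\E e^q$ is
at most its value for the Gaussian field with covariance $\LL^{-1}$, hence at
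most $e^{2\bar q}$, where $\bar q$ is the Gaussian mean of $q$. The same bound
holds for forms in the $Z_i$. We split the middle term of $\Gamma_W$ into its
spin part and its noise part. It is enough to show that each term has Gaussian
mean at most $A^C$, and that its sum over $\cS$ is at most $A^C$ times the
squared Cameron--Martin norm.

The construction of $k_j$ gives
$\|\theta_{10A}k_j(\cdot-y)\|_{(1)}\le A^C(1+|y|)^{-1.9}$. So, by the
Cauchy--Schwarz inequality, both spin terms are at most $A^C$ times
\begin{equation}\label{poin}
\int\frac{|\phi_y-\bar\phi_B|^2}{(1+|y|)^{5/2}}\,dy
\le C\int_B\!\int J(r)\min(r,1/r)^{1/2}|\phi_y-\phi_z|^2\,dy\,dz,
\qquad r=|y-z|.
\end{equation}
The factor $\min(r,1/r)^{1/2}$ is summable over the levels. Hence the right
sides add up to at most $C\la\phi,\LL\phi\ra$. The Gaussian mean of the first
spin term is at most $A^C\int(1+|p|)^{-1/2-9/10}dp$. For the second one,
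\eqref{poin} bounds the variance of $\int b\,(\phi-\bar\phi_B)$ by
$C\int b^2(1+|y|)^{5/2}$, and we sum this bound over an orthonormal basis for
$\|\cdot\|_{(1)}$.

A field of level $i>j$ is multiplied by at most $\Lambda^{-19/20}$,
$\Lambda=R^{i-j}$, when it is written in the units of level $j$. By
\eqref{zoom} the noise terms are thus at most
$A^C\sum_{i\ge j}\Lambda^{-3/2}z_{i,W}$, where $z_{i,W}$ is
$\|\theta_{10A}Z_i\|^2_{(1/2)}$, taken around the center of $W$ in the units
of level $i$. It has mean at most $A^C$. A block of level $i$ contains at most
$\Lambda+1$ centers of level $j$. The squared norms localized around the
successive blocks of level $i$ add up to at most $A^C\|Z_i\|_{(1)}^2$. Since
$\sum\Lambda^{-1/2}<\infty$, both required bounds follow. If $\ell_i>L$,
periodization gives $z_{i,W}$ an extra factor $\ell_i/L\le\Lambda$. This is
harmless in the mean, and in the sum over $\cS$ it is cancelled by the smaller
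number of centers.
\end{proof}

In the units of the box $\rho=\sqrt K$. Put $e=\eta(0)/|\eta(0)|$, denote the
projection orthogonal to $e$ by $\perp$, and let
\begin{equation}\label{Theta}
\Theta=\|\theta_A(\phi-\rho e)\|^2_{H^{-1/4}}
+\|\theta_A(\eta-\kappa\rho e)\|^2_{(1/2)}\le A^C(\Gamma_W+d_B^2).
\end{equation}
The inequality holds because
$|\eta(0)-\kappa\bar\phi_B|\le C\Gamma_W^{1/2}$. For a real function $f$ define
\[
X(f)=\la\phi^\perp,(\LL+k)f\ra-\la\eta^\perp,f\ra .
\]
Note that $\LL+k=\kappa+\LL_{J-k}$, where $\LL_{J-k}$ is built from $J-k$ as
$\LL$ is from $J$. So this operator has range less than $1$.

\begin{lemma}\label{LW}
Let $K\ge K_*$. Let $f_a$ be finitely many non-random functions supported in
$[-A/4,A/4]$, with $\|f_a\|_{C^3}\le F$. There is a function
$\zeta(\omega)\ge0$ such that for all $v_a\in e^\perp$
\[
\Bigl|\E_\omega\exp\Bigl(i\sum v_a\cdot X(f_a)\Bigr)-e^{-s^2/2}\Bigr|
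\le C_R\bar F^2K^{-c}(1+\E_\omega\Theta+\zeta),
\]
where $s^2=\sum v_a\cdot v_b\la f_a,(\LL+k)f_b\ra$ and
$\bar F=1+F\sum|v_a|$. For disjoint boxes,
$\E\exp\sum_{W\in\cS}\zeta_W\le3^{|\cS|}$.
\end{lemma}

\begin{proof}
Put $f=\sum f_av_a$ and $X=\sum v_a\cdot X(f_a)$. The vector field
$D\phi_x=\rho^{-1}(f_x\,(e\cdot\phi_x)-e\,(f_x\cdot\phi_x))$ rotates each
spin. Hence $\E_\omega(D\Psi+\Psi D\Phi)=0$ for smooth $\Psi$. Clearly
$DX=s^2+O(C_R\bar F^2\Theta^{1/2}/\rho)$.

Let $t=K^{-c_1}$ with a small $c_1$. Split $J-k$ into $J'=\theta_tJ$ and a
kernel $J''$, whose first few derivatives are at most $Ct^{-C}$. In the terms
of $D\Phi$ which contain $J''$ or $\eta$ we expand $\phi$ around $\rho e$ and
$\eta$ around $\kappa\rho e$. The linear part is
$-X+\la\phi^\perp,\LL_{J'}f\ra$, and $\|\LL_{J'}f\|_{C^1}\le C\bar Ft$. Thus
\begin{equation}\label{DPhi}
|D\Phi+X|\le C_R\bar F\bigl(t\,\Theta^{1/2}+t^{-C}\Theta/\rho\bigr)
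+\rho^{-1}\sum_{a,\mu,\nu}|v_a|\,|I_a^{\mu\nu}|,
\end{equation}
where $I_a^{\mu\nu}=\iint_{x<y}J'(x-y)(f_a(x)-f_a(y))
(\phi^\mu_x\phi^\nu_y-\phi^\nu_x\phi^\mu_y)$ is the short range current.

This current vanishes if $t$ is below the lattice spacing. Otherwise put
$q(x,y)=(tK)^{-1}\theta_A(x)\theta_{2t}(x-y)\theta_A(y)$. We claim that for
disjoint boxes, a fixed plane $(\mu,\nu)$, and any signs and indices
$a=a(W)$,
\begin{equation}\label{dia}
\E\exp\sum_{W\in\cS}\Bigl(\pm\frac{I_a^{\mu\nu}}{\rho F\sqrt t}
-\frac12\la\phi,q\phi\ra\Bigr)\le1 .
\end{equation}
Indeed, let $z=\phi^\mu+i\phi^\nu$. The exponential changes the coupling of
$z_x\bar z_y$ from $J$ to $J-q+ih$, where
$h^2\le J'^2r^2/(tK)\le Jq$. It changes the coupling of the other components
to $J-q$, and its diagonal terms are negative. Since $q\le J$, no coupling
grows in modulus. In the expansion of the partition function in powers of the
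couplings all single spin integrals are nonnegative. So the partition function
does not grow, which is \eqref{dia}.

For small $c_1$ we have $|\la\phi,q\phi\ra|\le C_R(1+\Theta)$. Let
$\zeta_a^{\mu\nu}$ be the positive part of
$\E_\omega\bigl(|I_a^{\mu\nu}|/(\rho F\sqrt t)-\frac12\la\phi,q\phi\ra\bigr)$.
By \eqref{dia}, \eqref{CI} and Jensen's inequality it satisfies the required
exponential bound. By H\"older's inequality so does its average $\zeta$ over
$a,\mu,\nu$. Thus
\[
\E_\omega(|D\Phi+X|+|DX-s^2|)\le C_R\bar F^2K^{-c}(1+\E_\omega\Theta+\zeta).
\]
The constant is proportional to the number of the $f_a$, which will be bounded
in terms of $R$ or fixed. With $\Psi=e^{iuX}$ we find that
$\varphi(u)=\E_\omega e^{iuX}$ satisfies $\varphi'=-us^2\varphi$ on $[0,1]$ up
to this error. Integration proves the lemma.
\end{proof}

\section{Estimates on the Influence of the Boundary. The proof of Theorem 3.1.}

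A {\it stretch} is the union of two boxes of the same level which share an end
block. Let $s,t$ be the configurations in its outer end blocks. Let $T(s,t)$
be the integral, over its other spins, of the factors of $e^\Phi$ which contain
these spins. We shall construct nonnegative functions with
\begin{equation}\label{ab}
a(s)\,b(t)\le T(s,t).
\end{equation}
They depend on the field $\eta_j$ on the stretch, and they are invariant under
a common rotation of spins and field. Using an independent randomization for
each stretch, we declare it {\it cut} with probability $ab/T$. On this event
the factor $T$ of the weight is replaced by $ab$, so that, given the field,
the stretch transmits no information. The randomizations of lower level
stretches in $[-4,4]$ are counted among the inner variables of a box. Formula
\eqref{CI} and the notion of rarity apply to stretches as well.

Let $\cC=(\LL+k)^{-1}$ on the infinite lattice. It is the Green function of a
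random walk killed at the rate $\kappa\asymp1$, with jumps shorter than $1$ and
bounded variance per unit time. Hence $\cC\ge0$ and
$\int\cC(x)e^{c|x|}dx\le C$. Let $b_a$ be the real and imaginary parts of
$\theta_8(x)e^{i\pi nx/16}$, $|n|\le\min(1/\delta,16\ell_j)$, and put
$f_a=\theta_{A/4}\,\cC b_a$.

\medskip\noindent{\bf Definition of regular data.} {\it The data $\omega$ of a
box of level $j$ are regular if
\begin{enumerate}
\item[(a)] $\E_\omega\Theta<R^{10}$;
\item[(b)] $\E_\omega\|\theta_8(e\cdot\phi-\rho)\|_{H^{-1}}<\delta$;
\item[(c)] the Prokhorov distance between the law of $(X(f_a))_a$ and the
Gaussian law of Lemma \ref{LW} is less than $\delta$;
\item[(d)] $\PP_\omega(\mathcal E)<\delta$ if $j>5$. Here we fix $R^4$ disjoint
stretches of level $j-5$ in each of $[-2,-1)$ and $[1,2)$, and $\mathcal E$ is
the event that on one of the two sides at least half of them are uncut.
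\end{enumerate}}

We prove \eqref{rad} together with two inductive hypotheses for stiff
$(n,\beta)$.

\medskip\noindent{\bf Hypothesis $I(n)$.} {\it Irregular boxes of levels at
most $n$ are $e^{-R^3}$-rare.}

\medskip\noindent{\bf Hypothesis $II(n)$.} {\it On the levels at most $n$ the
functions in \eqref{ab} are defined, and $1-ab/T$ is negligible except for
certain data, called defective, which are $e^{-R^2}$-rare.}

\medskip
Under $II(n)$ uncut stretches are $\vartheta$-rare with a negligible
$\vartheta$.

\begin{lemma}\label{Lreg}
If $(n,\beta)$ is stiff, then \eqref{rad} for the levels at most $n$ and
$II(n-1)$ imply $I(n)$.
\end{lemma}

\begin{proof}
We show that each of (a)--(d) fails $e^{-R^4}/\delta$-rarely, where for (b)
and (c) we may assume (a).

For (a), apply Jensen's inequality to the convex function
$\cosh(A^{-C}\sqrt x)$, and use \eqref{CI}, \eqref{Theta}, \eqref{rad} and
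Lemma \ref{LG}. This gives the rarity $C\exp(-A^{-C}R^5)$.

For (b), divide $[-8,8)$ into blocks $B'$ of length $h=R^{-q}$, or into sites
if $q>j$. Replacing $\phi$ by its means over the $B'$ changes the norm by at
most $Ch^{1/2}\Theta^{1/2}$. For every vector $u$ we have
$0\le|u|-e\cdot u\le C|u-\rho e|^2/\rho$. Hence the numbers
$e\cdot\bar\phi_{B'}$ agree with each other up to
$C_h(\sum|d_{B'}|+\Theta/\rho)$. Their mean over the central block $B$ is
$\rho+O(|d_B|+\Theta/\rho)$. So the expectation in (b) is at most
\[
Ch^{1/2}R^5+C_hR^{10}/\rho+C_h\E_\omega\Bigl(|d_B|+\sum|d_{B'}|\Bigr).
\]
We choose $h$, then $\tau$, then $K_*$. The last term exceeds $\delta/2$
sufficiently rarely by \eqref{rad}, \eqref{CI} and Jensen's inequality.

If (a) holds and $\zeta\le R^5$, then (c) holds for large $K_*$. This follows
from Lemma \ref{LW} and the continuity theorem, since the dimension and the
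covariances are bounded in terms of $R$.

Finally, $\mathcal E$ is $2\cdot2^{R^4}\vartheta^{R^4/2}$-rare by $II(n-1)$.
This settles (d).
\end{proof}

\begin{lemma}\label{Lfor}
Let $\omega$ be regular data of level $j$, and let $\pi$ be the Gaussian field
with values in $e^\perp$, mean $\cC\theta_A\eta^\perp$ and covariance $\cC$.
\begin{enumerate}
\item For $j-5\le i<j$ the $\PP_\omega$-law of $\eta_i$ on $[-3,3]$ differs
negligibly in total variation from the law of
$\eta+(k_i-k_j)(\rho e+\pi)+Z_i+\dots+Z_{j-1}$.
\item If $\omega'$ is regular and has the same field $\eta$, then the laws of
the spins in the central block under $\PP_\omega$ and $\PP_{\omega'}$ differ
negligibly in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
By the decay of $\cC$, the functions $b_a-(\LL+k)f_a$ and $\cC b_a-f_a$ have
$H^1$-norm at most $e^{-cA}\delta^{-C}$. So (a) and (c) allow us to couple the
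vectors $(\phi^\perp(b_a))_a$ and $(\pi(b_a))_a$ in such a way that their
difference is negligible outside an event of negligible probability. The
remaining Fourier modes contribute at most $C\delta^{3/4}$ times the
$H^{-1/4}$-norm to the $H^{-1}$-norm. Together with (b), this makes
$v=\theta_8(\phi-\rho e-\pi)$ negligible in $H^{-1}$, in the same sense. The
kernel $k_i-k_j$ has range less than $1$, and it is the covariance of the added
noise. By the Cameron--Martin formula the total variation distance, given $v$,
is at most $\la v,(k_i-k_j)v\ra^{1/2}\le R^C\|v\|_{H^{-1}}$. This proves (1).

For (2) take $i=\max(j-5,0)$. By (1) we can couple the fields $\eta_i$ of the
two systems so that they agree on $[-3,3]$ with negligible failure
probability. If $i=0$ we are done, since the spins are independent given
$\eta_0$. Otherwise sample the two systems independently, given these fields.
If $\mathcal E$ occurs in neither, then on each side some stretch is cut in
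both. Condition on the outermost such stretches and on everything beyond them.
By \eqref{ab} the spins between them have the same conditional law in the two
systems. Now use (d).
\end{proof}

\begin{lemma}\label{Lcut}
$I(n)$ implies $II(n)$.
\end{lemma}

\begin{proof}
Call the data $(s,t,\eta)$ of a stretch defective if, with conditional
probability at least $\delta$, one of its two boxes is irregular. This is
$2e^{-R^3}/\delta$-rare. Fix $\eta$. If all pairs $(s,t)$ are defective, put
$a=b=0$.

Otherwise let $u_1,u_2$ be the configurations in the central blocks of the two
boxes. They are independent given the shared end block. By Lemma \ref{Lfor}
there are laws $\gamma_1,\gamma_2$, depending only on $\eta$, and a negligible
$\delta_0$, such that for every non-defective pair the law of $(u_1,u_2)$ is
within $\delta_0$ of $\gamma_1\otimes\gamma_2$. Select such a pair $(s_0,t_0)$
and call this law $\PP_0$. The selection can be made measurably, and also
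covariantly, since $O(N)$ acts freely on almost every field.

By the Markov property, replacing $(s_0,t_0)$ by any $(s,t)$ multiplies the
weight of $(u_1,u_2)$ by a product $\alpha_s(u_1)\alpha'_t(u_2)$ of positive
functions. Thus $m:=T(s,t)/T(s_0,t_0)=\E_0\,\alpha_s\alpha'_t$. Put
$\delta_1=\delta_0^{1/4}$. Let $a(s)$ and $b(t)$ be the $\delta_1$-quantiles
of $\alpha_s$ under $\gamma_1$ and of $\alpha'_t$ under $\gamma_2$. For all
$s,t$ we get $m\ge(1-3\delta_1)ab$.

If $(s,t)$ is not defective, then
\[
\PP_0\bigl(\alpha_s\alpha'_t<(1-\delta_1)m\bigr)\le2\delta_0/\delta_1
<\delta_1^2-\delta_0\le\PP_0(\alpha_s\le a,\ \alpha'_t\le b),
\]
so that $ab\ge(1-\delta_1)m$. It remains to multiply $a$ by
$(1-3\delta_1)T(s_0,t_0)$.
\end{proof}

Next we describe one step from a level to the one below it. Call the field of
a box {\it moderate} if $\|\theta_A(\eta-\kappa\rho e)\|_{(1/2)}\le R^{1/20}$.
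Put $y_j=|\eta_j(0)|-\kappa_j\rho_j$, in the units of level $j$. Let
$\mu_j=R^{-1}(l_j/l_{j-1})^{1/2}$ be the factor which converts a field to the
units of level $j-1$.

\begin{lemma}\label{Lstep}
There is a Gaussian law $\gamma$ of fields on $[-5A,5A]$, in the units of
level $j-1$, which is invariant under the orthogonal maps fixing $e_1$ and has
the following property. Let $\omega$ be regular data of level $j$ with a
moderate field. Then, after a rotation, the $\PP_\omega$-law of $\eta_{j-1}$
differs negligibly from the translate of $\gamma$ by
\[
h=\mu_jy_je_1+h^\perp+h',\qquad h^\perp\perp e_1,\quad h'(0)=0 .
\]
The Cameron--Martin norms of $e_1$, $h$, $h'$ are at most $A^C$, $R^{-9/10}$,
$R^{-9/5}$, respectively. The rotation and $h$ depend only on the field.
\end{lemma}

\begin{proof}
Rotate $e$ to $e_1$ and use Lemma \ref{Lfor} with $i=j-1$. Let $\gamma$ be the
law of $\kappa_{j-1}\rho_je_1+\Delta_{j-1}(\pi-\E\pi)+Z_{j-1}$. The remaining
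shift has the longitudinal part $\mu_j(e\cdot\eta-\kappa\rho)$, which equals
$\mu_jy_j$ at the origin. Its transverse part is
$v=\mu_j(1+\Delta_{j-1}\cC)\theta_A\eta^\perp$. Here $\hat\Delta_{j-1}\le CR$
in the units of level $j$, so $\|v\|_{(1/2)}\le CR^{1/20}$. Put
$h^\perp=v-v(0)$. The bounds now follow from \eqref{zoom}, because the
covariance of $\gamma$ dominates that of $Z_{j-1}$.

The constant $v(0)$ is removed by a rotation through an angle at most
$C_RK^{-1/2}$. This rotation preserves the law of $Z_{j-1}$. It moves the other
terms by a function whose Cameron--Martin norm for $Z_{j-1}$ has expectation at
most $C_RK^{-1/2}$, which is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
On level $0$ we have $d_B=0$. Assume \eqref{rad} for the levels below $n$. Then
$I(n-1)$ and $II(n-1)$ hold by Lemmas \ref{Lreg} and \ref{Lcut}.

Divide a block $B$ into equal blocks $B'$. Let $m$ be the average of
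$|\bar\phi_{B'}|$, and $D$ the average of $|\bar\phi_{B'}-\bar\phi_B|^2$. Then
$|\bar\phi_B|\le m\le(|\bar\phi_B|^2+D)^{1/2}$. Distinguishing the cases
$m\ge\rho'/2$ and $m<\rho'/2$, we get for every $\rho'>0$
\begin{equation}\label{def}
\bigl||\bar\phi_B|-\rho'\bigr|\le2|m-\rho'|+2D/\rho' .
\end{equation}
If $B'$ is at most two levels below $B$, then $D\le C_R\Gamma_W$ for the box
with central block $B$. For $n\le2$ we put $\rho_n=\rho_0$ and let the $B'$ be
sites, so that the first term vanishes.

For $n\ge3$ let the $B'$ have level $n-2$, and let $x_{B'}$ be $d_{B'}/\tau$
truncated at $\pm A$. Consider the boxes of levels $n-1$ and $n-2$ centered at
the left end of $B'$. Call the data $\omega$ of the larger box {\it tame} if
they are regular, their field is moderate, and the smaller box is regular with
$\PP_\omega$-probability at least $1-\delta$. By $I(n-1)$, \eqref{Theta},
\eqref{rad} and Lemma \ref{LG}, non-tame boxes are $\vartheta$-rare with a
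negligible $\vartheta$.

For two tame data, Lemma \ref{Lstep} couples the fields of the smaller boxes up
to a rotation, with failure probability at most $CR^{-9/10}$. Lemma
\ref{Lfor}(2) then couples the variables $x_{B'}$. So there is a number
$\bar x\in[-A,A]$ with $|\E_\omega x_{B'}-\bar x|\le R^{-1/2}$ for all tame
$\omega$. Define
\[
\rho_n=\rho_{n-2}+\tau\bar x\,l_{n-2}^{-1/2}.
\]
Let $U_B$ be the average of $d_{B'}/\tau-\bar x$, and $U_B=0$ on the levels at
most $2$. By \eqref{def},
\begin{equation}\label{dB}
|d_B|/\tau\le3|U_B|+C_R\Gamma_W/(\tau\sqrt{K_*}).
\end{equation}

We claim that $\E\exp(R^{1/5}\sum_{B\in\cS}|U_B|)\le C^{|\cS|}$ for disjoint
blocks of levels at most $n$. We write
\[
d_{B'}/\tau-\bar x=(d_{B'}/\tau-x_{B'})+(\E_\omega x_{B'}-\bar x)
+(x_{B'}-\E_\omega x_{B'})
\]
and treat the three terms separately, using H\"older's inequality.

In the first term each of the $R^2$ blocks $B'$ gives a factor at most
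$1+e^{|d_{B'}|/\tau-A}$. By \eqref{rad} the product has expectation at most
$(1+3e^{-A})^{R^2|\cS|}$.

In the other two terms we omit the $B'$ whose larger box is not contained in
$B$. This changes the averages by $O(A^2/R)$. We split the remaining $B'$ into
$2AR$ residue classes, each with $q\asymp R/A$ disjoint boxes in every $B$. By
convexity it suffices to treat one class. The second term gives at most
$C^{|\cS|}$ times a factor $2$ for each non-tame box, with expectation at most
$(C(1+\vartheta)^q)^{|\cS|}$. For the third term, \eqref{CI} and Hoeffding's
lemma give $(2\exp(CR^{2/5}A^2/q))^{|\cS|}$. The claim is proved.

Now \eqref{rad} follows from \eqref{dB}, the claim, Lemma \ref{LG} and
H\"older's inequality, if $R$ and then $K_*$ are large. Finally, take
expectations in \eqref{def} with $\rho'=\rho_{n-1}$ and blocks $B'$ of level
$n-1$. This gives $l_n^{1/2}|\rho_n-\rho_{n-1}|\le C\tau+C_RK_*^{-1/2}\le1$.
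\end{proof}

\section{Estimates for Invariant Observables. The proof of Theorem 3.2.}

Let $W_j$ be the box of level $j$ centered at $0$. Attach a stretch of level
$j$ to each of its sides, sharing an end block with it. The {\it state} of
level $j$ consists of the field $\eta_j$ on $[-5A,5A]$, the information whether
both stretches are cut, and, if they are not, the spins in the end blocks of
$W_j$. Let $\mathcal F_j$ be generated by the state, the fields of levels at
least $j$, and all variables outside $[-5A,5A]$. These $\sigma$-algebras
decrease with $j$.

By \eqref{ab}, the conditional law of the inner variables of $W_j$ given
$\mathcal F_j$ depends only on the state. So the states form a Markov chain
running from coarse levels to fine ones. Denote by $\TT_j$ the conditional
expectation which takes functions of the state $j-1$ to functions of the state
$j$. It preserves rotation invariance.

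\medskip\noindent{\bf Good states.} For $j\ge1$ let $\mathcal A$ be the event
that $W_j$ is regular, that its two stretches are not defective, and that with
$\PP_\omega$-probability at least $1-\delta$ the two stretches of $W_{j-1}$ are
not defective. Call a field on $[-5A,5A]$ {\it exceptional} if
$\PP(\mathcal A^c|\eta)\ge\delta$. By $I(j)$ and $II(j)$ the exceptional fields
form an invariant set of probability at most $e^{-R}$.

A state is {\it good} if both stretches are cut and its field is moderate and
not exceptional. Otherwise it is {\it bad}. Given a good state, $\mathcal A$
fails with probability at most $2\delta$. Hence, up to a negligible error in
total variation, the next state has both stretches cut, and its field has the
law described in Lemma \ref{Lstep}.

\begin{lemma}\label{Lbad}
There is a negligible $\vartheta$ such that, for every set $\cS$ of stiff
levels, all states with levels in $\cS$ are bad with probability at most
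$\vartheta^{|\cS|}$.
\end{lemma}

\begin{proof}
It suffices to prove such a bound for each of three causes of badness. The
first is an uncut stretch. The stretches of different levels are disjoint, so
Hypothesis $II$ applies.

Call $\Sigma_j=\eta_j-Z_j$ {\it mild} if
$\|\theta_{10A}(\Sigma_j-\kappa\rho u)\|_{(1)}\le R^{1/30}$ for some unit
vector $u$. The second cause is that $\Sigma_j$ is not mild. Then either
$\Gamma_{W_j}>R^{1/30}$, or $|d_B|>1$ for the block $B=[1,2)$ of level $j$.
These blocks are disjoint, so Lemma \ref{LG} and \eqref{rad} apply.

The third cause is that $\Sigma_j$ is mild, but $\Sigma_j+Z_j$ is exceptional
or not moderate. Since $\Sigma_j$ is mild with probability at least $1/2$,
there is a mild $\Sigma$ for which $\Sigma+Z_j$ is exceptional with
probability at most $2e^{-R}$. By rotation invariance, the Cameron--Martin
formula and the Cauchy--Schwarz inequality, this probability is at most
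$2\exp(-R/2+CR^{1/15})$ for every mild $\Sigma$. Moreover, $\Sigma+Z_j$ is
moderate unless $\|\theta_{10A}Z_j\|_{(1/2)}>R^{1/30}$. So the third cause has
negligible probability given $\phi$ and the $Z_i$, $i>j$. We apply this
successively from the highest level downwards.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A2}]
We may assume that $\E Y=0$ and $\|Y\|=1$. Put $V_0=1$ and
\[
V_j=1+\tfrac12\Lambda_j\TT_jV_{j-1},
\]
where $\Lambda_j=1$ on good states and $\Lambda_j=R^{600}$ on bad ones. On the
level $j=i$ we add $|[Y]_i|^{200}$ to the right side. Expand this recursion and
use the Markov property, Lemma \ref{Lbad} and the Cauchy--Schwarz inequality.
This gives $\E V_j\le C$. For a function $U$ of the state $j$ put
\[
|U|_j=R^{1/2}\sup|U|\,V_j^{-1/200}.
\]
Let $o_j$ be $y_j$ truncated at $\pm R^{1/10}$, and let $o=o_0$. We claim that
for invariant $U$
\begin{equation}\label{rec}
\begin{gathered}
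\TT_j(\lambda o_{j-1}+U)={\rm const.}+\lambda'o_j+U',\\
|\lambda'-\mu_j\lambda|+|U'|_j\le R^{-4/3}(|\lambda|+|U|_{j-1}),
\end{gathered}
\end{equation}
where $(\lambda',U')$ depends linearly on $(\lambda,U)$.

First consider $o_{j-1}$. Under the Gaussian law of Lemma \ref{Lstep},
$y_{j-1}$ is the sum of a bounded constant, of $\mu_jy_j$, of
$e_1\cdot Z_{j-1}(0)$, and of an error whose absolute value has expectation at
most $C_RK^{-1/2}$. So $\TT_jo_{j-1}-{\rm const.}-\mu_jo_j$ is negligible on
good states. On bad states it is at most $CR^{1/10}$, while
$V_j^{1/200}\ge R^3/2$. Hence its norm is at most $R^{-2}$.

Now let $|U|\le V_{j-1}^{1/200}$. Put
$\tilde U=U\,{\bf 1}\{V_{j-1}\le R^{10}\}$, so that $|\tilde U|\le R^{1/20}$.
There is a good state at which $\TT_jV_{j-1}\le C$. From this state the event
$V_{j-1}>R^{10}$ has probability at most $CR^{-10}$. By Lemma \ref{Lstep} and
the Cameron--Martin formula it has probability at most $CR^{-5}$ from every
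good state. H\"older's inequality gives
$|\TT_j(U-\tilde U)|\le R^{-4}V_j^{1/200}$ on good states.

Let $\hat h$ be the linear Gaussian functional associated with a shift $h$.
The integral of $\tilde U$ against the translate of $\gamma$ by $h$ is
\[
\gamma(\tilde U)+\gamma(\tilde U\hat h)+O(R^{1/20}\|h\|^2).
\]
The part $h^\perp$ contributes nothing to the linear term, because $\tilde U$
and $\gamma$ are invariant under the reflection of $e_1^\perp$. Hence on good
states
\[
\TT_j\tilde U=\gamma(\tilde U)+\lambda'o_j+O(R^{-7/4}),\qquad
\lambda'=\mu_j\gamma(\tilde U\hat e_1),\qquad|\lambda'|\le R^{-9/10}.
\]
On bad states $|\TT_jU|\le(\TT_jV_{j-1})^{1/200}\le2R^{-3}V_j^{1/200}$, and
$|\gamma(\tilde U)+\lambda'o_j|\le R^{-2}V_j^{1/200}$. Taking into account the
factor $R^{1/2}$ in the norm, we obtain \eqref{rec}.

We iterate \eqref{rec}, starting from $(0,[Y]_i)$ on level $i$ for $Y$, and
from $(1,0)$ on level $0$ for $o$. The quantity $|\lambda|+|U|_j$ contracts by
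$R^{-0.9}$ in each step. Up to a factor $C_R$ it bounds the $L^2$-norm modulo
constants. This proves \eqref{c1}.

If $\lambda\ne0$ and $|U|_{j-1}\le|\lambda|$, then \eqref{rec} gives
$\lambda'\ne0$ and $|U'|_j\le|\lambda'|/2$. This applies to $o$ on all levels.
So we can choose $\alpha$ for which the coefficient $\lambda$ of $Y-\alpha o$
vanishes on level $n$. By the same observation, $Y-\alpha o$ must then satisfy
$|\lambda|\le|U|_j$ on all levels $i\le j\le n$. On level $i$ this gives
$|\lambda|\le|[Y]_i|_i+|\lambda|/2$, hence $|U|_i\le C_R$. In each step up to
level $n$ the norm of $U$ contracts by $2R^{-4/3}\le R^{-1.3}$. This proves
\eqref{c2}.
\end{proof}

Let $Y,Y'$ be observables of levels at most $i$, and let the pairs be stiff up
to the scale $|z|$. Condition around each of the two centers on the highest
available level $j$ with $20A\ell_j\le|z|$. Then \eqref{c1} gives
\begin{equation}\label{cov}
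|\Cov(Y(0),Y'(z))|\le C_R(1+|z|/\ell_i)^{-1.8}\|Y\|\,\|Y'\| .
\end{equation}

\section{The Recursion and Its Derivative. The proof of Theorems 3.3 and 3.4.}

From now on $R$ is fixed, and constants may depend on it. By \eqref{rad} and
\eqref{GD}, on every ring on which level $n$ is used,
\begin{equation}\label{pK}
l_np_n=K_n+O(K_n^{1/2}).
\end{equation}

We first sharpen the concentration of the length. Take an interval $B$ of
length $r$ within the stiff range, and halve it repeatedly, as evenly as
possible, down to single sites. If $B'$ has the halves $B'_\pm$, then
$|\bar\phi_{B'}|^2$ is the weighted mean of the $|\bar\phi_{B'_\pm}|^2$ minus
$|B'_+||B'_-||B'|^{-2}|\bar\phi_{B'_+}-\bar\phi_{B'_-}|^2$. Therefore
\begin{equation}\label{haar}
|\bar\phi_B|^2=\beta-\sum_{g\ge0}D_g,\qquad
\operatorname{Var}(l(r)D_g)\le C2^{-g/2},
\end{equation}
where $D_g$ is the weighted mean of the subtracted terms in generation $g$.
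Indeed, each of these terms has norm at most $C2^{\ep g}/l(r)$ by \eqref{GD},
and their covariances are summable by \eqref{cov}. So in the units of level $n$
the length of a block spin of this level is constant up to $O(K_n^{-1/2})$ in
$L^2$.

Let $\E_0$ refer to the Gaussian field on $\mathbb Z$ with $N-1$ independent
components of covariance $\LL^{-1}$.

\begin{lemma}\label{Lmom}
Let $(n,\beta)$ be stiff. Consider a fixed number of real test functions $b$
with sum zero which, in the units of level $n$, are supported in $[-H,H]$ and
have $C^{10}$-norm at most $H$, where $H\ge2$. For a product $\Psi$ of fixed
degree of the variables $\phi(b)\cdot\phi(b')$,
\[
|\E\Psi-\E_0\Psi|\le H^C\varsigma_n^c .
\]
\end{lemma}

\begin{proof}
Let $T$ be a small power of $1/\varsigma_n$. We may assume that $T$ is large
and $H\le T$, since otherwise the estimate follows from \eqref{GD}. Put
$f^0=\LL^{-1}b$ on $\mathbb Z$ and $f=\theta_Tf^0$. In our units
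$\LL(p)\ge c\min(|p|,|p|^{0.9})$, the function $\LL^{1/2}$ is subadditive, and
$\LL(q)\le C|q/p|^{0.9}\LL(p)$ for $|q|\le|p|$. So $\hat f^0$ is bounded, and it
is H\"older continuous on the scale $|p|$. It follows that
\begin{equation}\label{f0}
|\hat f(p)-\hat f^0(p)|\le H^C(1+|p|)^{-5}\min(1,|Tp|^{-c}).
\end{equation}
By \eqref{GD} we may thus replace $\phi(b)$ by $\phi(\LL f)$, with an
$L^2$-error $H^CT^{-c}$.

Take a concentric box of a level $j$ with $\ell_j/\ell_n\asymp T^2$. Then
$(j,\beta)$ is stiff and $K_j\ge K_n/2$. By \eqref{eta}, $X(f)$ differs from
$\phi^\perp(\LL f)$ by a noise term of variance at most
$C\la f,k_jf\ra\le H^C/T$. Lemma \ref{LW} applies with $F\le T^C$, and
$\E(\Theta+\zeta)\le C$.

For the longitudinal component $e\cdot\phi(b)$ we replace $b$ by its means over
blocks of length about $1/T$, or over sites if these are longer. By \eqref{GD}
this costs $H^CT^{-c}$. For such a block $B$ the number $e\cdot\bar\phi_B$
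differs from $|\bar\phi_B|$, and by \eqref{haar} from a constant, by at most
$T^CK_n^{-1/2}$ in $L^1$. The constant drops out, since $b$ has sum zero.

Thus, after $e$ is rotated to $e_1$, the joint characteristic function of the
$\phi(b)$ differs from the Gaussian one by at most $H^C\varsigma_n^c$ on the
unit ball. All moments are bounded by powers of $H$, by \eqref{GD}.
Approximating derivatives at $0$ by finite differences proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A3}]
Work in the units of level $n$. Let $b$ be the compactly supported
antidifference of $w_n-w_{n+1}$, and let $b'$ be the difference of
$w_n+w_{n+1}$. Choose their signs and directions so that
$\hat b\,\overline{\hat b'}=\hat w_n^2-\hat w_{n+1}^2$. Both have sum zero,
because $w_n-w_{n+1}$ is even. Put
\begin{equation}\label{PQ}
Q_n=\phi(b)\cdot\phi(b'),\qquad P_n=|\phi(w_n)|^2 .
\end{equation}
Then $\E P_n=l_np_n$, $\E Q_n=l_n(p_n-p_{n+1})$ and
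$\E_0Q_n=l_n(G_n-G_{n+1})$. Now apply Lemma \ref{Lmom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A4}]
Fix $j<n$ and write $K,\varsigma,P,Q$ for $K_j,\varsigma_j,P_j,Q_j$. Primes on
$p$ denote derivatives in $\beta$. We shall prove that
\begin{equation}\label{main}
|p'_j-p'_{j+1}|\le C\varsigma^cK^{-1}|p'_j|+C\beta^{-1/2}R^{-j/10}.
\end{equation}
This suffices. Indeed, $p_0'=1$ and $\beta,K\ge K_*$, so induction gives
$p'_j\ge2^{-j}$. The last term is then at most
$C\beta^{-1/2}(2R^{-1/10})^jp_j'$, and we can sum the resulting bounds on
$|\log(p'_{j+1}/p'_j)|$.

\smallskip\noindent{\it Step 1. An exact identity.} In \eqref{PQ} replace each
$\phi(b)$ by
\[
\la\eta_j-\eta_{j+1},\Delta_j^{-1}b\ra=\phi(b)+\la Z_j,\Delta_j^{-1}b\ra ,
\]
and likewise for $b'$ and $w_j$. Call the results $\tilde Q$ and $\tilde P$.
They are measurable with respect to every translate of $\mathcal F_j$. The
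added noise has bounded variance, by the smoothness of $\theta$. Its covariance
with $Z_j(x)$ is $b(x)$. Hence it is independent of the spins and of all fields
outside the support of $b$. Gaussian integration by parts gives, for $m\le j$,
\begin{equation}\label{id}
\Cov(\la\eta_m,\phi\ra,\tilde Q)=2\E Q+\Cov(\la\phi,k_m\phi\ra,Q),
\end{equation}
and the same for $P$. For $m=0$ the right side equals
$2\beta\,\frac d{d\beta}\E Q$.

\smallskip\noindent{\it Step 2. All responses are almost parallel.} For an
observable $Y$ of level $i$ put ${\bf Y}=\ell_i^{-1}\sum_zY(z)$ and
\[
\RR({\bf Y})=(\RR_1,\RR_2)
=\bigl(\Cov({\bf Y},\tilde Q),\ K^{-1/2}\Cov({\bf Y},\tilde P)\bigr).
\]
All moments of $\tilde Q$ and of $K^{-1/2}(\tilde P-K)$ are bounded. Let
$i\le j$. For $|z|\le C\ell_j$ we replace $Y(z)$ by $[Y]_j(z)$. For larger $z$
we can drop the tildes and argue as in \eqref{cov}. We do the same for
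$Y-\alpha(Y,j)o$. Theorem \ref{A2} gives a unit vector $v=(v_1,v_2)$, parallel
to the response of $o$ and independent of $Y$, such that
\begin{equation}\label{par}
|\RR({\bf Y})|\le CR^{0.1(j-i)}\|Y\|,\qquad
\operatorname{dist}(\RR({\bf Y}),\mathbb Rv)\le CR^{-0.3(j-i)}\|Y\| .
\end{equation}
If $i\ge j$ and $Y$ depends only on the spins, then
\begin{equation}\label{up}
|\RR({\bf Y})|\le CR^{-c(i-j)}\|Y\| .
\end{equation}
To see this, use translation invariance to replace $Q$ and $K^{-1/2}P$ by the
averages of their translates over a block of level $i$. By \eqref{cov} and
interpolation between $L^2$ and $L^{800}$, these averages have norm at most
$CR^{-c(i-j)}$. Then apply \eqref{cov} once more.

\smallskip\noindent{\it Step 3. Decomposition of the interaction.} Put
$\bar w_i=w_i*w_i$ and
\[
g_i=\kappa_m(\bar w_{i+1}-\bar w_i)\quad(i<m),\qquad
g_i=\Delta_i+\kappa_{i+1}\bar w_{i+1}-\kappa_i\bar w_i\quad(i\ge m).
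\]
Then $\sum_ig_i$ equals $k_m$ off the origin. Each $g_i$ is even, has sum zero,
has range at most $2\ell_{i+1}$, and is smooth on the scale $\ell_i$. So it is
the second difference of a kernel of the same range. Summing by parts, we can
write $\la\phi,g_i\phi\ra={\bf Y}_i$, where $Y_i$ is an observable of level
$i+1$ which is a quadratic form in $\nabla\phi$ with a smooth kernel. By
\eqref{GD},
\[
\|Y_i\|\le C\min(1,R^{-0.9(m-i)}).
\]
We combine the terms with $i\ge n+3$ into a single form. It has bounded
$L^2$-norm by \eqref{GD}, so it satisfies \eqref{up} by averaging over the
ring. Now \eqref{id}--\eqref{up} and \eqref{pK} give, for
${\bf O}_m=\la\eta_m,\phi\ra$,
\begin{equation}\label{crude}
\RR({\bf O}_m)=(0,2\sqrt K)+O(R^{0.1(j-m)}).
\end{equation}
By Step 1,
\begin{equation}\label{O0}
\RR({\bf O}_0)=2\beta l_j\,\bigl(p'_j-p'_{j+1},\ K^{-1/2}p'_j\bigr).
\end{equation}
If $R^j<K^2$, then $K\le C\beta R^{j/10}$ implies $R^{j/5}\le C\beta^{1/2}$. In
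this case \eqref{main} follows from \eqref{crude} with $m=0$.

\smallskip\noindent{\it Step 4. The direction $v$.} Otherwise choose $m\ge0$
with $R^{j-m}\asymp K^2$. We claim that
\begin{equation}\label{R1}
|\RR_1({\bf O}_m)|\le C\varsigma^c+C|v_1|K^{1/5}.
\end{equation}
Let $H=R^h$ be comparable to a small power of $1/\varsigma$. The terms
${\bf Y}_i$ with $|i-j|>h$ contribute at most $CH^{-c}+C|v_1|K^{1/5}$, by
\eqref{par} and \eqref{up}. This already proves \eqref{R1} if $\varsigma$ is
not small.

In the other terms we omit the translates $Y_i(z)$ with $|z|>H^{C_1}\ell_j$.
For large $C_1$ this costs at most $C/H$, by \eqref{cov}. It also costs at most
$C/H$ under $\E_0$, by Wick's formula and the bound \eqref{f0} on the tails of
$\LL^{-1}b$ and $\LL^{-1}b'$. To the remaining covariances we apply Lemma
\ref{Lmom}, after expanding the smooth kernels in Fourier series. The total
error is $H^C\varsigma^c$.

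With $g=\sum_{|i-j|\le h}g_i$ we are left, in the units of level $j$, with
\[
2\E_0Q+\Cov_0(\la\phi,g\phi\ra,Q)
=\frac{N-1}\pi\int\frac{(\LL+\hat g)\,(\hat w_j^2-\hat w_{j+1}^2)}{\LL^2}\,dp .
\]
The sum defining $g$ telescopes, and $k_{j-h}=J$ at distances above $1/H$.
Hence $|\LL+\hat g|\le CH^{-0.9}(1+p^2)$. Also
$(\hat w_j^2-\hat w_{j+1}^2)/\LL^2$ is bounded and rapidly decreasing. So the
integral is $O(H^{-0.9})$, and \eqref{R1} follows.

The variable ${\bf O}_m$ is of the form ${\bf Y}$ with
$Y=\la w_m\eta_m,\phi\ra$, in the units of level $m$. By \eqref{Theta} we have
$\|Y\|\le C\sqrt{K_m}$, and $\sqrt{K_m}\le\sqrt K+j-m\le C\sqrt K$. So
\eqref{par} gives $\RR({\bf O}_m)=av+O(K^{-0.1})$ for some number $a$, and
$|a|\ge\sqrt K$ by \eqref{crude}. Comparison with \eqref{R1} yields
\[
|v_1|\le C\varsigma^cK^{-1/2}.
\]
Finally, by \eqref{par}, the vector \eqref{O0} is within
$C\beta^{1/2}R^{-0.3j}$ of the line $\mathbb Rv$. This proves \eqref{main}.
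\end{proof}

\section{The Critical Region. The proof of Theorems 1.1 and 1.2.}

Let $p_n$ now refer to the infinite volume state, and let $x_n(\beta)$ be the
same quantity on the ring of length $\ell_{n+5}$. Estimates which are uniform
in $L$ pass to the limit. In particular both numbers satisfy \eqref{pK}, and
for stiff pairs
\begin{equation}\label{flow}
p_n-p_{n+1}=(1+O(K_n^{-c}))\,(G_n-G_{n+1}).
\end{equation}
We take $K_*$ so large that the error here is below $1/10$. By \eqref{sym} and
Condition 2,
\[
l_nG_n\ge c/\ep,\qquad G_n=(1+O(\ep))\,G(r)\quad
\text{for }\ell_n\le r\le\ell_{n+1}.
\]
In the situation of Theorem \ref{T2} we have $G_n\sim G(r)$ and
$l_nG_n\asymp n$ as $n\to\infty$.

Reflection positivity gives $S_\beta(r)=\int_{[0,1]}(1-u)^{|r|}\,m(du)$ with a
probability measure $m$. The bound on $\hat S_\beta(1/\ell_n)$ contained in
\eqref{GD} says that
$\beta\int\min(u\ell_n,1/(u\ell_n))\,m(du)\le C/l_n$. Up to a constant, this
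integrand dominates the difference between $(1-u)^r$ and the $\bar w_n$-average
of $(1-u)^{|x|}$. Hence
\begin{equation}\label{Sp}
\beta S_\beta(r)=p_n+O(1/l_n),\qquad \ell_n\le r\le\ell_{n+1}.
\end{equation}

\medskip\noindent{\bf The critical point.} Put
$I_n=\{\beta\colon x_j(\beta)\ge G_j/2\text{ for all }j\le n\}$. By induction
and \eqref{pK}, on $I_n$ we have $K_j\ge l_jG_j/3\ge c/\ep$ for $j\le n$. If
$\ep_0$ is small, then $(n+5,\beta)$ is stiff, and $x_j/p_j$ is close to $1$
for $j\le n+1$. By Theorem \ref{A4},
\begin{equation}\label{Dn}
D_n^{-1}\le x_n'\le D_n\quad\text{on }I_{n-1},\qquad
D_n=\exp\Bigl(C+C\sum_{j<n}(l_jG_j)^{-1-c}\Bigr).
\end{equation}
The numbers $D_n$ are bounded in Theorem \ref{T2}, and they are at most
$C\ell_n^{C\ep^{1+c}}$ in Theorem \ref{T1}.

Suppose that $\beta\in I_n$ and $x_n\ge2G_n$. By \eqref{flow} and induction,
$p_j-1.1G_j$ is nondecreasing for $j\ge n$, and $\beta$ stays in every $I_j$.
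Since $p_j\to\beta M^2$, we get
\begin{equation}\label{ord}
\beta\in\bigcap_jI_j,\qquad G_n/2\le\beta M^2(\beta)\le p_n .
\end{equation}
This applies with $n=0$ to all $\beta\ge2G_0$. By \eqref{Dn} and induction each
$I_n$ is a closed half-line. We define $\beta_c$ by
$\bigcap I_n=[\beta_c,\infty)$. On this half-line \eqref{flow} gives
\begin{equation}\label{sum}
p_n=\beta M^2(\beta)+(1+O(\ep^c))\,G_n,
\end{equation}
and in Theorem \ref{T2} the error tends to $0$ as $n\to\infty$.

In particular $x_j(\beta_c)\ge0.9G_j$ for all $j$, so $\beta_c$ is an interior
point of each $I_n$. If $M(\beta_c)$ were positive, then $x_n(\beta_c)>2G_n$
for some $n$. By continuity \eqref{ord} would apply to some $\beta<\beta_c$,
which is impossible. Hence $M(\beta_c)=0$. Formula \eqref{sum} with $n=0$ gives
$\beta_c=(1+O(\ep^c))\,G(1)$.

\medskip\noindent{\bf The magnetization.} Let $\beta=\beta_c+t$, $t>0$. By
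\eqref{Dn}, $x_n(\beta)\ge t/D_n$. So there is a first $n$ with
$x_n(\beta)\ge2G_n$, and $M(\beta)>0$ by \eqref{ord}. As $t\to0$ this $n$ tends
to infinity. By its minimality and \eqref{flow}, $x_n(\beta)\le3G_n$. Thus
$\beta M^2(\beta)\asymp G_n$ and $x_n(\beta)-x_n(\beta_c)\asymp G_n$. Now
\eqref{Dn} gives
\begin{equation}\label{t}
c\,G_n/D_n\le t\le C\,G_nD_n .
\end{equation}
This proves both statements about the magnetization, after decreasing $c$.

\medskip\noindent{\bf The correlation length.} Let $\beta=\beta_c-t$ with small
$t$, and let $n$ be the first index with $\beta\notin I_n$. Then
$x_n(\beta_c)-x_n(\beta)\asymp G_n$, so \eqref{t} holds again. Let $n_1\le n$
be the first index with $p_{n_1}\le0.6G_{n_1}$. By \eqref{flow},
\[
0\le p_j\le0.9G_j-0.3G_{n_1}
\]
for $j\ge n_1$, as long as $(j-1,\beta)$ is stiff. So there is a first level
$n_2>n$ which is not stiff, and $G_{n_2}\ge G_{n_1}/3$. On this level
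$p_{n_2}\le2K_*/l_{n_2}$, which is much smaller than $G_{n_2}$. By \eqref{Sp}
and \eqref{sum},
\begin{equation}\label{xi}
\ell_{n_1}\le\xi(\beta)\le\ell_{n_2},\qquad G_{n_1}\asymp G_n\asymp G_{n_2}.
\end{equation}
We have $G(r)\asymp r^{-\ep}$ in Theorem \ref{T1}, and
$G(r)\asymp(\log r)^{1-\lambda}$ in Theorem \ref{T2}. So \eqref{t} and
\eqref{xi} prove the statements about $\xi$.

\medskip\noindent{\bf The limit theorems.} Part (2) of Theorem \ref{T2} follows
from \eqref{Sp} and \eqref{sum}. For $\beta\ge\beta_c$ we have $K_n\to\infty$.
By \eqref{haar}, the variable $\beta l(r)|\bar\sigma_r|^2$ has bounded
variance, and its mean tends to infinity. With rotation invariance this proves
Part (3).

For Part (4), \eqref{haar} reduces the problem to finitely many generations,
that is, to the squares of finitely many Haar coefficients. By \eqref{GD} we
may approximate the Haar functions in $L^2$ by smooth functions of mean zero.
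Lemma \ref{Lmom} gives the convergence of all joint moments. The limit field is
$X$, since on the scale $r$ the symbol $\LL(p)$ tends to $\pi|p|$.

\medskip\noindent{\bf The susceptibility.} Let $N\le4$. We use the following
inequality of Dunlop \cite{Du} and of Kunz, Pfister and Vuillermot \cite{KPV}.
If $F_1$ and $F_2$ are monomials in the first and in the second components of
the spins, respectively, then
\begin{equation}\label{neg}
\E F_1F_2\le\E F_1\,\E F_2 .
\end{equation}
Put $u=\bar\phi_{[1,r]}$ and $q(r)=\E|u|^2$. By rotation invariance,
$\E(u^1)^{2k+2}=(2k+1)\E(u^1)^{2k}(u^2)^2$. So \eqref{neg} gives
$\E|u|^6\le Cq^3$.

For every $\beta<\beta_c$ there is an $r_0$ with $l(r_0)q(r_0)\le2K_*$. We take
$r_0=1$ if $\beta<K_*$. Otherwise we take $r_0=\ell_{n_2}$, since the
construction of $n_2$ did not need $t$ to be small.

Let $u'=\bar\phi_{[2r+1,3r]}$. Take a function $f$ supported in $[-r,2r]$,
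equal to $1$ on $[1,r]$, with Lipschitz constant $1/r$. Let $D$ rotate the spin
at $x$ in the plane $(1,2)$ with the speed $f_x$. Let $\Phi=-\beta\mathcal H_L$
and $F=u^1u'^2-u^2u'^1$. Integration by parts gives $\E DF=-\E F\,D\Phi$, and,
in the limit $L\to\infty$,
\[
\E(D\Phi)^2=\frac{2\beta}N\sum_{x<y}J(y-x)(f_x-f_y)^2S_\beta(y-x)
\le C\,l(r)q(r).
\]
Put $\varkappa=\E|u-u'|^2/q$. Then $|\E DF|=\frac2Nq\,|1-\varkappa/2|$, and
$\E F^2\le\E|u|^2|u-u'|^2\le Cq^2\varkappa^{1/2}$. Consequently
\[
1-\varkappa/2\le C\varkappa^{1/4}(l(r)q(r))^{1/2}.
\]
If $l(r)q(r)\le2K_*$, this forces $\varkappa\ge c(K_*)$. Therefore
$q(4r)\le(1-c'(K_*))\,q(r)$. Since $\ep_0$ is chosen after $K_*$, the product
$l(r)q(r)$ decreases geometrically along $r=4^kr_0$. Hence for some
$r\le C(K_*)\,r_0(\log 3r_0)^{C(K_*)}$ we have
\[
\varphi:=\beta\sum_{|y|\le r<|z|}J(|y-z|)S_\beta(y)
\le C\,l(r)q(r)\log3r\le\tfrac14 .
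\]

We finish with the argument of Aizenman and Simon \cite{AS}. Rotate the spins
in $[-r,r]$ in the plane $(1,2)$ and apply integration by parts to
$\sigma_0^1\sigma_x^2$, $|x|>r$. With the periodized $J$ this gives
\[
\E\sigma_0^2\sigma_x^2=\beta\sum_{|y|\le r<|z|}J(|y-z|)\,
\E\,\sigma_0^1\sigma_x^2(\sigma_y^1\sigma_z^2-\sigma_y^2\sigma_z^1).
\]
Every monomial has a nonnegative expectation, so we may drop the second term.
To the first one we apply \eqref{neg}. Summing over $x$, we find that the
susceptibility of all large rings in our sequence satisfies
$\chi_L\le2r+1+\chi_L/2$. Hence $\chi(\beta)\le4r+2<\infty$.

In the other direction, the monotonicity of $S_\beta$ and the definition of
$\xi$ give $\chi\ge\frac12(\xi-1)S_{\beta_c}(\xi)$, and
$S_{\beta_c}(\xi)\asymp G(\xi)$. Combining these two bounds with \eqref{t} and
\eqref{xi}, we obtain the statements about $\chi$. Theorems \ref{T1} and
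\ref{T2} are proved. \qed

\end{document}
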